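\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,mathtools}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cA}{\mathcal{A}}

\begin{document}

\title{On uniform exponential growth in groups of formal power series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the growth rates of non-metabelian groups of one-variable formal power series in characteristic zero are bounded below by an absolute constant greater than one. Over a finite field, in two or more variables, we prove uniform exponential growth for every finitely generated group with open closure.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a group with a finite generating set $S$, and let $B_S(L)$ be the set of products of at most $L$ elements of $S\cup S^{-1}$. The \emph{growth rate} of $G$ with respect to $S$ is
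$$\omega(G,S)=\lim_{L\to\infty}|B_S(L)|^{1/L}.$$
The group has \emph{exponential growth} if $\omega(G,S)>1$, a condition that does not depend on $S$. It has \emph{uniform exponential growth} if $\inf_S\omega(G,S)>1$.

For a field $K$, let $\cA_n(K)$ be the group of $K$-algebra automorphisms of $K[[x_1,\ldots,x_n]]$. Thus $\cA_1(K)$ is isomorphic to the group of series $a_1z+a_2z^2+\cdots$, $a_1\ne0$, under composition. Taylor expansion embeds the group ${\rm Diff}(\mathbb C,0)$ of germs of biholomorphisms in $\cA_1(\mathbb C)$. It also embeds the group ${\rm Diff}^\omega_+([0,1])$ of increasing real-analytic diffeomorphisms of the interval in $\cA_1(\mathbb R)$.

Gromov \cite{GLP} asked whether exponential growth is always uniform. Wilson \cite{Wil} showed that it is not, and the question became: \emph{in which natural classes of groups is exponential growth uniform?} Osin \cite{Osin} proved that a finitely generated solvable group is virtually nilpotent or has uniform exponential growth. Eskin, Mozes, and Oh \cite{EMO} obtained the same alternative for linear groups in characteristic zero, and Breuillard and Gelander \cite{BG} treated all fields. Breuillard \cite{Br08} showed that for linear groups that are not virtually solvable, the lower bound can be taken to depend only on the dimension.

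The proofs for linear groups produce two short words that generate a free semigroup. Much less is known about free subobjects in $\cA_1(K)$. This group has a rich supply of subgroups, including surface groups \cite{CCGS}, but the Tits alternative is an open problem even for real-analytic diffeomorphisms (see \cite[\S11]{Nav}). Non-solvable groups of convergent series can be studied by the dynamical methods of Nakai \cite{Nak}, which use iterates of the generators with no bound on their length. We know of no earlier lower bound for their growth rates that is independent of the generating set. Our main result settles Gromov's question for all these groups, with no assumption of convergence.

\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ with the following property. Let $K$ be a field of characteristic zero and let $G\le\cA_1(K)$ be finitely generated.
\begin{enumerate}
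\item If $G$ is not metabelian, then $\omega(G,S)\ge1+c$ for every finite generating set $S$.
\item In all cases, $G$ is virtually abelian or has uniform exponential growth.
\end{enumerate}
In particular, this holds for finitely generated subgroups of ${\rm Diff}(\mathbb C,0)$ and of ${\rm Diff}^\omega_+([0,1])$.
\end{theorem}

The restriction in (1) is a natural one. The series $\lambda z/(1+\mu z)$ form a copy of the affine group, and an absolute bound for its subgroups of exponential growth would imply Lehmer's conjecture \cite{Br07}.

Theorem \ref{thm:main} fails in characteristic $p$. Camina \cite{Cam} showed that every finitely generated pro-$p$ group embeds in $\cA_1(\mathbb F_p)$, so $\cA_n(\mathbb F_p)$ contains Grigorchuk's $p$-groups of intermediate growth \cite{Gri85}. One can instead consider subgroups whose closure in the profinite group $\cA_n(\mathbb F_q)$ is open. The standard tools here are Hilbert series of graded group algebras \cite{Gri89} and the Solovay--Kitaev procedure (see \cite{Bra} for one variable), which lead to lower bounds of the form $\exp(L^\alpha)$ with $\alpha<1$. In two or more variables we obtain a uniform exponential bound.

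\begin{theorem}\label{thm:finite}
Let $n\ge2$ and let $U$ be an open subgroup of $\cA_n(\mathbb F_q)$. There is a constant $c(U)>0$ such that $\omega(\langle S\rangle,S)\ge1+c(U)$ for every finite set $S$ that generates a dense subgroup of $U$.
\end{theorem}

Our proofs do not produce free subsemigroups, and they leave the Tits alternative open. We concatenate many words that are already known to be distinct, and between them we insert much shorter words that are tangent to the identity to very high order. The insertions cause the high coefficients of the product to record its individual factors. Each repetition of this step loses a small proportion of the entropy, and the losses are summable.

The use of commutators to pass from one scale to the next comes from the Solovay--Kitaev procedure \cite{DN}. In characteristic zero our short words are built from those of Elkasapy \cite{Elk}, which Kuperberg \cite{Kup} used to accelerate that procedure.

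The paper is organized as follows. In \S2, we prove the entropy inequality on which both theorems rest. In \S3, we construct short words of prescribed depth and estimate the entropy of a random linear combination. We prove Theorem \ref{thm:main} in \S4 and Theorem \ref{thm:finite} in \S5.

\section{An inequality for products with inserted elements}

In this section $K$ and $n$ are arbitrary. Let $\mathfrak m$ be the maximal ideal of $K[[x_1,\ldots,x_n]]$. For $k\ge1$, let $\cN_k$ be the normal subgroup of $\cA_n(K)$ that acts trivially modulo $\mathfrak m^{k+1}$. We write $\cN=\cN_1$, and we put $\cN_k=\cN$ for $k\le0$. An element of $\cN_k\setminus\cN_{k+1}$ is said to have \emph{depth} $k$.

Let $W_k$ be the space of derivations $\sum\xi_i\partial_i$ in which each $\xi_i$ is homogeneous of degree $k+1$. If $k\ge1$ and $\sigma\in\cN_k$, then the operator $\sigma-1$ raises degrees by at least $k$, and its component of degree $k$ is a derivation $c_k(\sigma)\in W_k$. The map $c_k:\cN_k\to W_k$ is a surjective homomorphism with kernel $\cN_{k+1}$.

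We write $[\sigma,\tau]=\sigma\tau\sigma^{-1}\tau^{-1}$ for group elements. The identity $[\sigma,\tau]-1=(\sigma\tau-\tau\sigma)\sigma^{-1}\tau^{-1}$ shows that for $j,k\ge1$, $\sigma\in\cN_j$, and $\tau\in\cN_k$, we have
\begin{equation}\label{eq:bracket}
[\sigma,\tau]\in\cN_{j+k},\qquad c_{j+k}([\sigma,\tau])=[c_j(\sigma),c_k(\tau)].
\end{equation}
In particular, $\cN_t/\cN_{t+1}$ is central in $\cN/\cN_{t+1}$.

Given $m$-tuples $x,w,g\in\cN^m$, we define
$$P_i^w(x)=x_1w_1x_2w_2\cdots x_iw_i,\qquad R^{w,g}(x)=\prod_{i=1}^mP_i^w(x)\,g_i\,P_i^w(x)^{-1},$$
where the product is taken in increasing order of $i$. If $wg=(w_1g_1,\ldots,w_mg_m)$, then
\begin{equation}\label{eq:record}
P_m^{wg}(x)=R^{w,g}(x)\,P_m^w(x).
\end{equation}

\begin{lemma}\label{lem:compare}
Let $x,x^\circ,w,g\in\cN^m$, let $t\ge1$, and put $\delta_i=P_i^w(x^\circ)^{-1}P_i^w(x)$. If $[\delta_i,g_i]\in\cN_t$ for all $i$, then $R^{w,g}(x)R^{w,g}(x^\circ)^{-1}$ lies in $\cN_t$, and its image under $c_t$ is $\sum_ic_t([\delta_i,g_i])$.
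\end{lemma}

\begin{proof}
With $P=P_i^w(x^\circ)$, the $i$th factor of $R^{w,g}(x)$ is $(P[\delta_i,g_i]P^{-1})(Pg_iP^{-1})$. Since $[\delta_i,g_i]$ is central in $\cN$ modulo $\cN_{t+1}$, the result follows.
\end{proof}

All logarithms are to base $2$, all random variables take finitely many values, and $H$ denotes Shannon entropy. Fix a finite subset $S$ of $\cA_n(K)$, and let $\beta(L,d)$ be the number of cosets of $\cN_d$ that meet $B_S(L)\cap\cN$.

If $R^{w,g}(x)$ determines $x$, then by \eqref{eq:record} one of $P_m^w(x)$ and $P_m^{wg}(x)$ carries at least half of the entropy of $x$. The next result recovers almost all of the entropy by repeating this observation at increasing depths.

\begin{proposition}\label{prop:amplify}
Let $A$ be a nonempty subset of $B_S(L)\cap\cN$, let $X$ be uniformly distributed on $A^m$, let $\varepsilon\ge0$, and let $d_0\le d_1\le\cdots\le d_k$ be integers. Suppose that for every $j\in\{1,\ldots,k\}$ and every $w\in\cN^m$ there is some $g\in(B_S(\ell)\cap\cN_{d_{j-1}})^m$ such that
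$$H\bigl(X\mid R^{w,g}(X)\bmod\cN_{d_j}\bigr)\le\varepsilon H(X).$$
Then
$$\log\beta\bigl(m(L+k\ell),d_k\bigr)\ge(1-\varepsilon-2^{-k})\,m\log|A|.$$
\end{proposition}

\begin{proof}
We show by induction on $j$ that there is some $w\in(B_S(j\ell)\cap\cN)^m$ for which $V_j=P_m^w(X)\bmod\cN_{d_j}$ satisfies
$$H(X\mid V_j)\le(\varepsilon+2^{-j})H(X).$$
For $j=0$ we take $w=(1,\ldots,1)$.

Suppose that $w$ has been found for $j-1$, and put $V=V_{j-1}$. Choose $g$ as in the hypothesis, and let $V'$ and $V''$ be the classes of $P_m^w(X)$ and $P_m^{wg}(X)$ modulo $\cN_{d_j}$. Each of them determines $V$, since $g_i\in\cN_{d_{j-1}}$ for all $i$. By \eqref{eq:record}, together they determine $R^{w,g}(X)\bmod\cN_{d_j}$. All these variables are functions of $X$, so
$$H(V'\mid V)+H(V''\mid V)\ge H(V',V''\mid V)\ge H(X\mid V)-\varepsilon H(X).$$
Let $V_j$ be whichever of $V',V''$ has the larger entropy conditional on $V$. Then
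$$H(X\mid V_j)=H(X\mid V)-H(V_j\mid V)\le\tfrac12\bigl(H(X\mid V)+\varepsilon H(X)\bigr),$$
which completes the induction.

It follows that $H(V_k)\ge(1-\varepsilon-2^{-k})m\log|A|$. Every value of $V_k$ is represented in $B_S(m(L+k\ell))\cap\cN$, and the result follows.
\end{proof}

\section{Short commutators and preliminary estimates}

In this section and the next, $n=1$ and $K$ has characteristic zero. We identify $W_k$ with $K$ by means of the basis vector $z^{k+1}\partial$. If $\sigma$ has depth $k$, we call $c_k(\sigma)$ its \emph{leading coefficient}. Equation \eqref{eq:bracket} becomes
\begin{equation}\label{eq:witt}
c_{j+k}([\sigma,\tau])=(k-j)\,c_j(\sigma)\,c_k(\tau).
\end{equation}
Thus the commutator of two elements of distinct depths $j$ and $k$ has depth exactly $j+k$.

We fix elements $u,v\in\cN$ of depths $a,b$ with $a<b\le2a$, and we measure lengths with respect to $\{u,v\}$. Let $\varphi=(1+\sqrt5)/2$ and $\theta=\log_\varphi2=1.4404\ldots$.

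\begin{lemma}\label{lem:depth}
For every real $t\ge a$ there is an element of length at most $16(t/a)^\theta$ whose depth lies in $(t-a,t]$.
\end{lemma}

\begin{proof}
We use the recursion of Elkasapy \cite{Elk}. Put
$$u_0=u,\qquad v_0=u^{-1}v,\qquad u_{i+1}=u_iv_i,\qquad v_{i+1}=u_i^{-1}v_i^{-1}.$$
Then $u_i$ and $v_i$ have length at most $2^{i+1}$. We have $u_1=v$, and $v_i=u_i^{-1}u_{i+1}$ gives
$$u_{i+2}=[u_i,v_i]=[u_{i+1},u_i^{-1}].$$
By \eqref{eq:witt}, the depths $f_i$ of the $u_i$ satisfy $f_0=a$, $f_1=b$, and $f_{i+2}=f_{i+1}+f_i$. In particular, $f_i\ge a\varphi^{i-1}$.

We claim that if $f_i\le t<f_{i+1}$, then some element of length at most $2^{i+3}$ has depth in $(t-a,t]$. Put $t'=t-f_i$. If $t'<a$, which is always the case when $i\le1$, we take $u_i$. Otherwise $i\ge2$ and $a\le t'<f_{i-1}$. By induction on $i$ there is an element $y$ of length at most $2^{i+1}$ with depth in $(t'-a,t']$. This depth is less than $f_i$, so $[u_i,y]$ has depth in $(t-a,t]$, and its length is at most $2^{i+3}$. This proves the claim.

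Finally, $2^{i+3}=16\varphi^{\theta(i-1)}\le16(t/a)^\theta$.
\end{proof}

\begin{lemma}\label{lem:coeff}
For every real $\Lambda\ge1$ there are at least $2^\Lambda$ elements of length at most $128\Lambda^3$ that have a common depth, at most $6a\Lambda$, and distinct leading coefficients.
\end{lemma}

\begin{proof}
Call a sequence $y_0,\ldots,y_{2^s}$ an \emph{$s$-sequence} if its terms have length at most $8\cdot4^s$, have a common depth at most $3a\cdot2^s$, and have leading coefficients $\mu,2\mu,4\mu,\ldots$ for some $\mu\ne0$. We claim that for each $s\ge0$ there are three $s$-sequences of pairwise distinct depths.

For $s=0$ we take $(y,y^2)$ with $y\in\{u,v,[u,v]\}$. If $(y_j)$ and $(y'_j)$ are $s$-sequences of distinct depths, then \eqref{eq:witt} shows that we get an $(s+1)$-sequence by choosing one commutator $[y_j,y'_{j'}]$ for each value of $j+j'$. The pairwise sums of three distinct numbers are distinct, so the claim follows by induction.

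Now choose $s$ with $\Lambda\le2^s<2\Lambda$, and consider the elements
$$y_{2^s}\prod_{j<2^s}y_j^{\epsilon_j},\qquad\epsilon_j\in\{0,1\}.$$
Their leading coefficients are distinct positive integer multiples of $\mu$, and their lengths are at most $16\cdot8^s\le128\Lambda^3$.
\end{proof}

\begin{lemma}\label{lem:words}
Let $\Lambda\ge1$ and $t\ge14a\Lambda$. There is a set of at least $2^\Lambda$ elements of length at most $32(t/a)^\theta+256\Lambda^3$ that have a common depth in $(t-a,t]$ and distinct leading coefficients.
\end{lemma}

\begin{proof}
Let $o\le6a\Lambda$ be the common depth in Lemma \ref{lem:coeff}. Lemma \ref{lem:depth}, applied to $t-o$, gives an element whose depth lies in $(t-o-a,t-o]$ and hence exceeds $o$. By \eqref{eq:witt}, its commutators with the elements of Lemma \ref{lem:coeff} have the required properties.
\end{proof}

The next estimate is based on the principle of universal hashing \cite{CW}. It has no additive constant. This is what makes our final bound independent of the depths of $u$ and $v$.

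\begin{lemma}\label{lem:hash}
Let $U$ and $V$ be independent $K$-valued random variables, let $\Lambda>0$, and let $\Gamma$ be a finite subset of $K^\times$ with $|\Gamma|\ge2^\Lambda$. Then the average of $H(U,V\mid U+\gamma V)$ over $\gamma\in\Gamma$ is at most
$$\frac6\Lambda\bigl(H(U)+H(V)+H(U)H(V)\bigr).$$
\end{lemma}

\begin{proof}
For a pair $(x,y)$ in the support of $(U,V)$, put $p_x=\Pr(U=x)$, $q_y=\Pr(V=y)$, $I=-\log p_x$, and $J=-\log q_y$. Then $H(U,V\mid U+\gamma V)=\sum_{x,y}p_xq_y\psi_\gamma(x,y)$, where
$$\psi_\gamma(x,y)=\log\frac{\Pr(U+\gamma V=x+\gamma y)}{p_xq_y}\le I+J.$$
Two distinct pairs give the same value of $x+\gamma y$ for at most one $\gamma$. Call a pair \emph{common} if $I+J\le\Lambda/2$ and \emph{rare} otherwise. There are at most $2^{\Lambda/2}$ common pairs. By Markov's inequality, the total probability $\rho$ of the rare pairs is at most $2(H(U)+H(V))/\Lambda$.

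If $(x,y)$ is common, then by concavity the average of $\psi_\gamma(x,y)$ over $\gamma$ is at most
$$\log\bigl(1+2^{-\Lambda}(2^{I+J}-1)\bigr)\le2^{-\Lambda}2^{I+J}(I+J)\le2^{-\Lambda/2}(I+J).$$

Now let $(x,y)$ be rare. The proportion of $\gamma$ for which $x+\gamma y$ is also the value given by some common pair is at most $2^{-\Lambda/2}$. These $\gamma$ contribute at most $2^{-\Lambda/2}(I+J)$ to the average. Let $\sigma_\gamma(s)$ be the total probability of the rare pairs that give the value $s$. For the remaining $\gamma$ we have
\begin{align*}
\psi_\gamma(x,y)&=\min(I,J)+\log\frac{\sigma_\gamma(x+\gamma y)}{\min(p_x,q_y)}\\
&\le\frac{4IJ}\Lambda+\frac{\sigma_\gamma(x+\gamma y)}{p_x}+\frac{\sigma_\gamma(x+\gamma y)}{q_y},
\end{align*}
since $\max(I,J)>\Lambda/4$ and $\log r\le r$ for $r>0$.

We sum these nonnegative bounds with weights $p_xq_y$. For each $\gamma$ we have $\sum_yq_y\sum_x\sigma_\gamma(x+\gamma y)\le\rho$. Since $\gamma\ne0$, we also have $\sum_xp_x\sum_y\sigma_\gamma(x+\gamma y)\le\rho$. The required average is therefore at most
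$$2^{-\Lambda/2}\bigl(H(U)+H(V)\bigr)+\frac4\Lambda H(U)H(V)+2\rho.$$
As $2^{-\Lambda/2}\le2/\Lambda$, the result follows.
\end{proof}

\begin{corollary}\label{cor:hash}
Let $Y_1,\ldots,Y_m$ be independent $K$-valued random variables with entropies $\eta_1,\ldots,\eta_m$. Choose $\gamma_1,\ldots,\gamma_m$ independently and uniformly from finite subsets of $K^\times$, each of size at least $2^\Lambda$. Then the average of $H(Y_1,\ldots,Y_m\mid\sum\gamma_iY_i)$ over these choices is at most
$$\frac6\Lambda\Bigl(m\sum_i\eta_i+\sum_{i<k}\eta_i\eta_k\Bigr).$$
\end{corollary}

\begin{proof}
Put $U_k=\sum_{i\le k}\gamma_iY_i$. For fixed $\gamma_1,\ldots,\gamma_m$, the conditional entropy in question equals
$$\sum_k\bigl(H(U_{k-1})+\eta_k-H(U_k)\bigr)=\sum_kH(U_{k-1},Y_k\mid U_{k-1}+\gamma_kY_k).$$
We apply Lemma \ref{lem:hash} to each term and use $H(U_{k-1})\le\sum_{i<k}\eta_i$.
\end{proof}

\section{The main construction and proof of Theorem \ref{thm:main}}

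We first verify the hypothesis of Proposition \ref{prop:amplify}. We have no control over how the entropy of a random series is distributed among its coefficients. For this reason we choose the depths of the inserted elements at random, as well as their leading coefficients.

\begin{lemma}\label{lem:key}
Let $d\ge1$, let $A\subseteq\cN$ be a finite nonempty set whose elements are distinct modulo $\cN_d$, and put $h=\log|A|$. Let $O_1,\ldots,O_m$ be sets of $\Delta$ integers each, contained in $[d,T-d]$, with $\max O_i<\min O_{i+1}$. For each $o\in\bigcup O_i$, let $\Gamma_o$ be a finite set of at least $2^\Lambda$ elements of depth $o$ with distinct leading coefficients. Let $X$ be uniform on $A^m$. Then for every $w\in\cN^m$ there is a tuple $g$ with entries in $\bigcup_o\Gamma_o$ such that
$$H\bigl(X\mid R^{w,g}(X)\bmod\cN_T\bigr)\le\frac{6m}\Lambda\Bigl(1+\frac h\Delta\Bigr)H(X).$$
\end{lemma}

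\begin{proof}
For $j\in\mathbb Z$, let
$$e_j=H(X_1\bmod\cN_{j+1}\mid X_1\bmod\cN_j).$$
Then $e_j=0$ unless $1\le j<d$, and $\sum_je_j=h$.

Fix $o_i\in O_i$ and $g_i\in\Gamma_{o_i}$ for the moment, and put
$$F_t=(X_i\bmod\cN_{t-o_i})_{i=1}^m,\qquad\overline R=R^{w,g}(X)\bmod\cN_T.$$
The variable $F_1$ is constant, $F_{t+1}$ determines $F_t$, and $F_T$ determines $X$. Hence
\begin{equation}\label{eq:chain}
H(X\mid\overline R)=\sum_{t=1}^{T-1}H(F_{t+1}\mid F_t,\overline R).
\end{equation}

Fix $t$ and condition on a value $f$ of $F_t$. Choose $x^\circ\in A^m$ that gives this value, independently of $g$. Let $j_i=t-o_i$ and $I=\{i:1\le j_i<d\}$. For $i\notin I$, the class of $X_i$ modulo $\cN_{j_i+1}$ is determined by $f$. For $i\in I$, this class carries the same information as
$$Y_i=c_{j_i}\bigl((x_i^\circ w_i)^{-1}X_iw_i\bigr).$$
The $Y_i$ are independent under the conditional distribution. Let $\eta_i(f)$ be their entropies, with $\eta_i(f)=0$ for $i\notin I$. Then $\eta_i(f)$ depends only on the $i$th component of $f$, and its mean over $f$ is $e_{j_i}$.

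Let $\delta_i=P_i^w(x^\circ)^{-1}P_i^w(X)$. If $k<i$, then $j_k\ge j_i+1$, so $X_k\equiv x_k^\circ$ modulo $\cN_{j_i+1}$. Therefore
$$\delta_i\equiv(x_i^\circ w_i)^{-1}X_iw_i\pmod{\cN_{j_i+1}}.$$
For $i\notin I$ this gives $\delta_i\in\cN_{j_i+1}$, and hence $[\delta_i,g_i]\in\cN_{t+1}$. For $i\in I$ it gives $\delta_i\in\cN_{j_i}$ and $c_{j_i}(\delta_i)=Y_i$. By Lemma \ref{lem:compare} and \eqref{eq:witt}, on the event $F_t=f$ the variable $\overline R$ determines
$$\sum_{i\in I}(o_i-j_i)\,c_{o_i}(g_i)\,Y_i.$$
Here $o_i-j_i$ is nonzero in $K$, because $j_i<d\le o_i$.

Now choose the $g_i\in\Gamma_{o_i}$ independently and uniformly. We apply Corollary \ref{cor:hash} for each $f$ and then average over $f$, using the independence of the components of $F_t$. By \eqref{eq:chain}, the average of $H(X\mid\overline R)$ over $g$ is at most
$$\frac6\Lambda\sum_t\Bigl(m\sum_ie_{t-o_i}+\sum_{i<k}e_{t-o_i}e_{t-o_k}\Bigr).$$

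Finally, choose the $o_i\in O_i$ independently and uniformly. For each $t$ the mean of $e_{t-o_k}$ is at most $h/\Delta$, while $\sum_te_{t-o_i}\le h$. The mean of the last display is thus at most $(6m^2h/\Lambda)(1+h/\Delta)$. Since $H(X)=mh$, some choice of $g$ satisfies the required inequality.
\end{proof}

\begin{theorem}\label{thm:pair}
There is an absolute constant $c_0>0$ such that $\log\omega(\langle u,v\rangle,\{u,v\})\ge c_0$ whenever $u,v\in\cN$ have depths $a,b$ with $a<b\le2a$.
\end{theorem}

\begin{proof}
Take $S=\{u,v\}$. Throughout the proof $L$ is a real number at least $L_0$, where $L_0$ is a sufficiently large absolute constant. Put
$$M=L^{1/301},\qquad d(L)=a\lfloor M^{207.5}\rfloor,\qquad h(L)=\log\beta(L,d(L)),$$
and let
$$m=\lceil M\rceil,\quad k=\lceil\log M\rceil,\quad\Delta=\lceil M^{206}\rceil,\quad\Lambda=M^{100},\quad\ell=288M^{300}.$$
We claim that $L'=m(L+k\ell)$ satisfies
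\begin{equation}\label{eq:step}
\frac{h(L')}{L'}\ge(1-M^{-1/2})\,\frac{h(L)}L.
\end{equation}

Let $d=d(L)$, and let $A\subseteq B_S(L)$ contain one element from each coset of $\cN_d$ that meets $B_S(L)$. Then $\log|A|=h(L)\le L\log5\le3M^{301}$. Define $d_0=d$ and $d_j=d_{j-1}+am\Delta+d$. For large $L_0$ we have
$$14a\Lambda\le d_0,\qquad d_k\le a(k+1)(M^{207.5}+4M^{207})\le aM^{208}.$$

Fix $j\in\{1,\ldots,k\}$, and apply Lemma \ref{lem:words} with $t=d_{j-1}+ar$ for $r=1,\ldots,m\Delta$. We obtain $m\Delta$ distinct depths $o\in(d_{j-1},d_j-d]$. For each of them we obtain a set $\Gamma_o$ of at least $2^\Lambda$ elements of depth $o$ with distinct leading coefficients. Since $208\theta<300$, all these elements have length at most $\ell$.

We divide the depths into $m$ consecutive sets of size $\Delta$ and apply Lemma \ref{lem:key} with $T=d_j$. Since
$$\frac{6m}\Lambda\Bigl(1+\frac{h(L)}\Delta\Bigr)\le12M^{-99}(1+3M^{95})\le\frac1M,$$
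the hypothesis of Proposition \ref{prop:amplify} holds with $\varepsilon=1/M$. Thus
$$\log\beta(L',d_k)\ge(1-2/M)\,m\,h(L).$$
We have $L'\ge M^{302}$ and $207.5\cdot302/301>208.1$, so $d(L')\ge aM^{208}\ge d_k$. Consequently
$$\frac{h(L')}{L'}\ge\frac{1-2/M}{1+288k/M}\cdot\frac{h(L)}L,$$
which gives \eqref{eq:step}. None of the conditions imposed on $L_0$ involves $K$, $u$, $v$, or $a$.

Now let $L_{i+1}=L_i'$ and $M_i=L_i^{1/301}$. Then $M_{i+1}\ge M_i^{302/301}$, so $\prod_i(1-M_i^{-1/2})\ge1/2$ for large $L_0$. The elements $1$ and $u$ are distinct modulo $\cN_{d(L_0)}$, so $h(L_0)\ge1$. It follows that
$$\log|B_S(L_i)|\ge h(L_i)\ge\frac{L_i}{2L_0}\qquad\text{for all }i.$$
Since $L_i\to\infty$, we may take $c_0=1/(2L_0)$.
\end{proof}

To pass to arbitrary generating sets we need one standard observation.

\begin{lemma}\label{lem:centralizer}
The centralizer in $\cN$ of a nontrivial element $f\in\cN$ is abelian.
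\end{lemma}

\begin{proof}
By \eqref{eq:witt}, every nontrivial element of the centralizer has the same depth $k$ as $f$. The commutator of two such elements lies both in the centralizer and in $\cN_{2k}$, so it is trivial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that $G$ is not metabelian, and let $S$ be a finite generating set. Since $\cA_1(K)/\cN\cong K^\times$, the set
$$C=\{s[t,t']s^{-1}:s\in S\cup\{1\},\ t,t'\in S\}$$
lies in $\cN$. We claim that two of its elements do not commute.

Suppose otherwise. Choose $t,t'\in S$ with $f=[t,t']\ne1$, and let $Z$ be the centralizer of $f$ in $\cN$. Then $C\subseteq Z$. By Lemma \ref{lem:centralizer}, $Z$ is abelian and is the centralizer in $\cN$ of each of its nontrivial elements. Since $sfs^{-1}\in Z$, we get $sZs^{-1}=Z$ for all $s\in S$. Thus $Z$ is normalized by $G$ and contains the commutators of the generators. It follows that $[G,G]\le Z$, a contradiction.

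Choose $f,f'\in C$ with $u=[f,f']\ne1$, and put $v=[f,u]$. The depth $a$ of $u$ exceeds the depth of $f$, so by \eqref{eq:witt} the depth $b$ of $v$ satisfies $a<b<2a$. Both $u$ and $v$ lie in $B_S(60)$. Theorem \ref{thm:pair} now gives $\log\omega(G,S)\ge c_0/60$, which proves (1).

By (1) and the theorem of Osin stated in the introduction, $G$ is virtually nilpotent or has uniform exponential growth. To prove (2), it therefore suffices to show that every nilpotent subgroup $G_0$ of $\cA_1(K)$ is virtually abelian.

If $G_0\cap\cN=1$, then $G_0$ is abelian. Otherwise $G_0\cap\cN$ has nontrivial center, and so it is abelian by Lemma \ref{lem:centralizer}. Let $f\in G_0\cap\cN$ have depth $k$. If $g\in G_0$ has image $\lambda$ in $K^\times$, then $c_k([g,y])=(\lambda^k-1)c_k(y)$ for all $y\in\cN_k$. Applying this repeatedly, starting with $y=f$, we see that nilpotency forces $\lambda^k=1$. Hence $G_0\cap\cN$ has finite index in $G_0$, and the result follows.
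\end{proof}

\section{Finite fields and proof of Theorem \ref{thm:finite}}

In this section $K=\mathbb F_q$ has characteristic $p$ and $n\ge2$. Here $p$th powers supply the short words, and monomials take the place of random leading coefficients.

Fix a positive integer $e\equiv-1\pmod p$ with $\cN_e\le U$, and let $\xi_1,\ldots,\xi_D$ be a basis of $W_e$. Note that $D\ge e$. Let $S$ be a finite set that generates a dense subgroup of $U$, and put
$$\kappa(t)=|\cA_n(K)/\cN_t|\le q^{n(t+1)^n}.$$
The diameter of a connected Cayley graph is less than its number of vertices. So for $t\ge e$, every element of $W_t$ has the form $c_t(y)$ with $y\in B_S(\kappa(t+1))\cap\cN_t$. This is the only property of $S$ that we use.

\begin{lemma}\label{lem:detect}
A polynomial vector field that commutes with all of $W_e$ is zero.
\end{lemma}

\begin{proof}
Let $\zeta=\sum\zeta_i\partial_i$ commute with $W_e$. The monomial $\mu=x_1^{e+1-p}$ is a $p$th power, so every derivation annihilates it. Since $\zeta$ commutes with $\mu x_1^p\partial_j$ for all $j$, each $\zeta_i$ lies in $K[x_1^p,\ldots,x_n^p]$. For $i\ne j$ we then have
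$$0=[\zeta,\mu x_ix_j^{p-1}\partial_1]=\mu\bigl(\zeta_ix_j^{p-1}-\zeta_jx_ix_j^{p-2}\bigr)\partial_1.$$
The exponents of $x_i$ in the two terms are congruent to $0$ and $1$ modulo $p$, respectively. Hence $\zeta_i=0$.
\end{proof}

\begin{lemma}\label{lem:frobenius}
Let $Q\ge p$ be a power of $p$, let $\mu$ be a monomial of degree $N\ge e$, and let $\xi\in W_e$. Then there is some $y\in\cN_{QN+e}$ of length at most $2Q\kappa(pN+1)$ with $c_{QN+e}(y)=\mu^Q\xi$.
\end{lemma}

\begin{proof}
The Euler derivation $E=\sum x_i\partial_i$ satisfies $E^p=E$ and $[E,\xi]=e\xi=-\xi$. Choose $\sigma\in\cN_{pN}$ and $\tau\in\cN_e$, both of length at most $\kappa(pN+1)$, with $c_{pN}(\sigma)=\mu^pE$ and $c_e(\tau)=\xi$.

In characteristic $p$ we have $\sigma^{Q/p}-1=(\sigma-1)^{Q/p}$. So $\sigma^{Q/p}$ lies in $\cN_{QN}$, and its image under $c_{QN}$ is $(\mu^pE)^{Q/p}=\mu^QE$. By \eqref{eq:bracket}, the element $y=[\tau,\sigma^{Q/p}]$ has the required properties.
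\end{proof}

\begin{proposition}\label{prop:finite}
Let $k\ge1$, $d\ge e$, and $L>0$. Put $r=8p(D+k)$ and $\ell=4pD\kappa(r^2)d$. Then there is an integer $d'$ with $d\le d'\le r^2d/2$ such that
$$\log\beta\bigl(r^2(L+k\ell),d'\bigr)\ge(1-2^{-k})\,r^2\log\beta(L,d).$$
\end{proposition}

\begin{proof}
Let $A\subseteq B_S(L)\cap\cN$ consist of $\beta(L,d)$ elements that are distinct modulo $\cN_d$. Choose a power $Q$ of $p$ with $d+e<Q\le2pd$. Put $m=r^2$ and $d_j=Q(rD+jr+1)$ for $0\le j\le k$. Then $d'=d_k$ satisfies
$$d\le d'\le4pr(D+k)d=r^2d/2.$$
It suffices to verify the hypothesis of Proposition \ref{prop:amplify} with $\varepsilon=0$.

Fix $j\in\{1,\ldots,k\}$ and $w\in\cN^m$. Divide $\{1,\ldots,m\}$ into consecutive intervals $I_1,\ldots,I_r$ of size $r$, and let $N_s=rD+(j-1)r+s$. Since $n\ge2$, there are at least $rD$ monomials of degree $N_s$. We may therefore choose distinct monomials $\mu_{i,l}$ of this degree for $i\in I_s$ and $1\le l\le D$.

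Multiplying $D$ elements given by Lemma \ref{lem:frobenius}, we obtain for each $i\in I_s$ an element $g_i\in\cN_{QN_s+e}$ with
$$c_{QN_s+e}(g_i)=\sum_{l=1}^D\mu_{i,l}^Q\,\xi_l.$$
Each $g_i$ lies in $\cN_{d_{j-1}}$. Its length is at most $\ell$, because $pN_s+1\le r^2$. We claim that $x\mapsto R^{w,g}(x)\bmod\cN_{d_j}$ is injective on $A^m$.

Let $x\ne x^\circ$ be in $A^m$, and define $\delta_i$ as in Lemma \ref{lem:compare}. Suppose that the first index at which $x$ and $x^\circ$ differ lies in $I_s$. At that index $\delta_i\notin\cN_d$. So the least depth $\nu$ of a nontrivial $\delta_i$ with $i\in I_s$ is less than $d$. Put $t=QN_s+e+\nu$, so that
$$t<Q(N_s+1)\le d_j.$$
For $i$ in an earlier interval we have $\delta_i=1$, and for $i$ in a later interval we have $g_i\in\cN_{t+1}$. Lemma \ref{lem:compare} and \eqref{eq:bracket} give
$$c_t\bigl(R^{w,g}(x)R^{w,g}(x^\circ)^{-1}\bigr)=\sum_{i\in I_s}\sum_{l=1}^D\mu_{i,l}^Q\,[c_\nu(\delta_i),\xi_l].$$
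The coefficients of each bracket have degree $\nu+e+1<Q$, so different terms of this sum have no monomial in common. By Lemma \ref{lem:detect}, at least one term is nonzero. Hence the sum is nonzero, and the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
Start with $d^{(0)}=e+1$ and $L_0=\kappa(e+1)$, so that $\beta(L_0,d^{(0)})\ge2$. Given $L_i$ and $d^{(i)}$, apply Proposition \ref{prop:finite} with $k_i=\lceil2\log(i+2)\rceil$. Let $r_i$, $\ell_i$, and $d^{(i+1)}$ be the resulting values of $r$, $\ell$, and $d'$, and put $L_{i+1}=r_i^2(L_i+k_i\ell_i)$. Then
$$\frac{\log\beta(L_{i+1},d^{(i+1)})}{L_{i+1}}\ge\frac{1-2^{-k_i}}{1+k_i\ell_i/L_i}\cdot\frac{\log\beta(L_i,d^{(i)})}{L_i}.$$

The ratio $d^{(i)}/L_i$ is at least halved at each step. Thus
$$\frac{k_i\ell_i}{L_i}\le4pDk_i\,\kappa(r_i^2)\,2^{-i}\,\frac{d^{(0)}}{L_0}.$$
Since $\log\kappa(r_i^2)=O((\log(i+2))^{2n})$, the right-hand side is summable, and its sum depends only on $q$, $n$, and $e$. Also $\sum_i2^{-k_i}\le\sum_i(i+2)^{-2}<1$.

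Hence $L_i^{-1}\log|B_S(L_i)|$ is bounded below by a positive constant that depends only on $q$, $n$, and $e$. Since $L_i\to\infty$, the result follows.
\end{proof}

\end{document}
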